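\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\qede}{\hspace*{\fill}$\Diamond$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\id}{\,\mathrm{d}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ms}{\mu_\star}
\newcommand{\tr}{\mathsf{T}}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\Cl}{Cl}

\title{The smallest limit point of\\ nonreciprocal Mahler measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

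\begin{document}
\maketitle

\begin{abstract}
  We prove that $M(1+x+y)=1.38135\ldots$ is the smallest limit point of the
  Mahler measures of nonreciprocal algebraic numbers, and the only one below
  $1.402$. All but finitely many of the measures in this range come from
  trinomials. The proof rests on an extremal property of $1+x+y$: an irreducible
  nonreciprocal integer polynomial whose Newton polytope has dimension at least
  two is either a trinomial with the same measure or has measure above $1.402$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Smyth's formula \cite{smyth81} for the logarithmic Mahler measure,
\begin{equation}\label{eq:smyth}
  \ms:=\mu(1+x+y)=\frac1\pi\Cl_2\Big(\frac\pi3\Big)=0.3230659\ldots,
\end{equation}
is the first of the log-sine evaluations studied in \cite{bbsw}. Interest in this
number goes back to Lehmer's problem \cite{lehmer} and to Boyd's investigation
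\cite{boyd} of the range of Mahler's measure, where
$\beta:=e^{\ms}=1.3813564\ldots$ appears as the limit of the measures of
$x^n+x+1$.

Let $\N$ be the set of Mahler measures $M(P)$ of irreducible nonreciprocal
polynomials $P\in\Z[x]$. Improving on Breusch \cite{breusch}, Smyth
\cite{smyth71} proved in 1971 that the least element of $\N$ is
$\theta_0=1.3247\ldots$, the real root of $x^3-x-1$. He also showed that
$\theta_0$ is isolated, and Dixon and Dubickas \cite{dd} widened the gap above it
to $0.00026$. The bound $\theta_0$ extends to several variables
\cite[Thm.~70]{schinzel}. About the rest of $\N$, Smyth's survey
\cite[\S5.1]{survey} records two observations: $\beta$ is the smallest
\emph{known} limit point, and every \emph{known} small element comes from a
trinomial. For Pisot numbers, Dufresnoy and Pisot \cite{dp} showed in 1955 that the
smallest limit point is the golden ratio, and described the numbers below it. To our knowledge
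the corresponding question for $\N$ has remained open.

Here we answer it. We prove that
\begin{equation}\label{eq:main}
  \text{$\beta$ is the only limit point of $\N$ below $1.402$},
\end{equation}
and that all but finitely many elements of $\N$ below $1.402$ are measures of
trinomials $x^a\pm x^b\pm1$ (Theorem \ref{thm:one}). Behind this lies a sharp
inequality in several variables (Theorem \ref{thm:several}): the number
\eqref{eq:smyth} is the least measure of an irreducible nonreciprocal integer
polynomial whose Newton polytope is not a segment, and only trinomials come near
it.

Section \ref{sec:prelim} fixes notation and recalls the coefficient inequality
that underlies the work of Salem \cite{salem} and Smyth \cite{smyth71}. In
Section \ref{sec:res} we prove a sharp lower bound for the geometric mean of
$|p|^2+\lambda^2|q|^2$, for integer polynomials $p$ and $q$ of different degrees.
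Section \ref{sec:several} applies these two tools along the edges of the Newton
polygon and arrives at Theorem \ref{thm:several}. In Section \ref{sec:one} we
show that a sequence of nonreciprocal polynomials of small measure has a limit in
several variables, and we deduce \eqref{eq:main}. No machine computation is used.

\section{Preliminaries}\label{sec:prelim}

Let $\T$ be the unit circle. Integrals over $\T^n$ refer to Haar measure of total
mass one. For a nonzero Laurent polynomial $P$ we write
\[
  \mu(P):=\int_{\T^n}\log|P|,\qquad M(P):=e^{\mu(P)}.
\]
By Jensen's formula, in one variable $M(P)$ is at least the modulus of the first
and of the last nonzero coefficient. Hence $\mu(P)\ge0$ whenever $P$ has integer
coefficients. For Laurent polynomials $A,B$ in one variable, the same formula gives
\[
  T(A,B):=\int_\T\log\max\{|A|,|B|\}=\mu(A+yB).
\]
In particular $\ms=T(1+x,1)$.

We work in the factorial ring $\R_n:=\Z[x_1^{\pm1},\ldots,x_n^{\pm1}]$. Its units
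are the monomials with coefficient $\pm1$, and $P\doteq Q$ means that $P/Q$ is a
unit. Put $\bar P:=P(x_1^{-1},\ldots,x_n^{-1})$, so that $|\bar P|=|P|$ on
$\T^n$. We call $P$ \emph{reciprocal} if $\bar P\doteq P$. The \emph{dimension}
of $P$ is that of its Newton polytope. The \emph{degree} of $p\in\R_1$ is the
difference between its largest and smallest exponents. A \emph{unit trinomial}
has exactly three terms, each with coefficient $\pm1$. Every unit trinomial of
dimension two has logarithmic measure $\ms$.

\begin{lemma}[A Schur inequality]\label{lem:schur}
  Let $A,B\in\C[z]$ with $a:=|A(0)|>0$ and $b:=|B(0)|>0$, and put
  $M:=e^{T(A,B)}$. Then $M\ge\max\{a,b\}$. If
  $B(0)A-A(0)B=qz^j+O(z^{j+1})$ with $j\ge1$, then
  \begin{equation}\label{eq:schur}
    |q|\le(a+b)\Big(M-\frac{ab}{M}\Big).
  \end{equation}
\end{lemma}

\begin{proof}
  Let $\Omega$ be the outer function with $|\Omega|=\max\{|A|,|B|\}$ on $\T$ and
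  $\Omega(0)=M$. Then $g:=A/\Omega$ and $h:=B/\Omega$ are bounded by $1$ in the
  unit disc, which gives the first claim. Their Taylor coefficients satisfy
  $|g_j|\le1-|g_0|^2$ and $|h_j|\le1-|h_0|^2$; to see this, average over the
  rotations of order $j$ and use the Schwarz--Pick lemma. Since
  $q/M=B(0)g_j-A(0)h_j$, we obtain
  $|q|/M\le b(1-a^2/M^2)+a(1-b^2/M^2)$, which is \eqref{eq:schur}.
\end{proof}

For $u,v\ge0$ set
\[
  \ell(u,v):=\log\frac{v+\sqrt{v^2+16u^2}}{4},\qquad
  \ell_0:=\ell(1,1)=0.24746\ldots.
\]

\begin{corollary}\label{cor:schur}
  \begin{enumerate}[(a)]
    \item If $A,B\in\C[z]$ satisfy $A(0)=B(0)=p\ne0$ and
      $A-B=qz^j+O(z^{j+1})$ with $j\ge1$, then $T(A,B)\ge\ell(|p|,|q|)$.
    \item If $A,B\in\R_1$ are nonzero and $A\not\doteq B$, then
      $T(A,B)\ge\ell_0$.
  \end{enumerate}
\end{corollary}

\begin{proof}
  In (a), inequality \eqref{eq:schur} reads $|q|\le2(M-|p|^2/M)$, and we solve
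  for $M$. In (b), multiply by units so that $A$ and $B$ are polynomials with
  positive constant terms. If one of these exceeds $1$, then $T(A,B)\ge\log2$.
  Otherwise (a) applies with $p=1$ and $|q|\ge1$.
\end{proof}

\section{A resultant inequality}\label{sec:res}

The constant $\ell_0$ is well below $\ms$. We shall bridge the difference by
applying Corollary \ref{cor:schur}(a) with $p$ and $q$ depending on a further
variable, in such a way that $q/p$ has poles. The next theorem measures what the
poles contribute. The matrix identity in its proof is the Riccati equation
familiar from spectral factorization.

\begin{theorem}[Geometric mean of a sum of two squares]\label{thm:res}
  Let $p,q\in\R_1$ be nonzero with $\deg q<\deg p$. Then, for all $\lambda>0$,
  \begin{equation}\label{eq:res}
    \frac12\int_\T\log\big(|p|^2+\lambda^2|q|^2\big)\ge\arsinh\frac\lambda2 .
  \end{equation}
\end{theorem}

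\begin{proof}
  Dividing $p$ and $q$ by a common factor does not increase the left-hand side.
  So we may assume that they are coprime polynomials with $p(0)q(0)\ne0$. Put
  $d:=\deg p\ge1$. By the Fej\'er--Riesz theorem,
  $|p|^2+\lambda^2|q|^2=|\Omega|^2$ on $\T$ for a real polynomial $\Omega$ of
  degree at most $d$ without zeros in the closed unit disc. Put
  $\sigma:=\Omega(0)^2$. The left-hand side of \eqref{eq:res} is
  $\frac12\log\sigma$, so it suffices to show that $\sigma\ge1$ and
  $\sigma+1/\sigma\ge2+\lambda^2$.

  Identify the real polynomials $v$ of degree less than $d$ with their
  coefficient vectors. For a real polynomial $u=\sum_{i=0}^d u_ix^i$, define
  $d\times d$ matrices $U_0,U_1$ by $uv=U_0v+x^dU_1v$. Both are Toeplitz: $U_0$
  is lower triangular with diagonal $u_0$, and $U_1$ is upper triangular with
  diagonal $u_d$. The entries of $U_0^\tr U_0+U_1^\tr U_1$ and of $U_0^\tr U_1$
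  are Fourier coefficients of $|u|^2$. Let $P_i,Q_i,W_i$ be the matrices attached
  to $p,\lambda q,\Omega$, and define $X,Y,Z$ by
  \[
    S:=\begin{pmatrix}P_0&P_1\\Q_0&Q_1\end{pmatrix},\qquad
    S^\tr S=\begin{pmatrix}X&Y\\Y^\tr&Z\end{pmatrix}.
  \]
  Then $X+Z=W_0^\tr W_0+W_1^\tr W_1$ and $Y=W_0^\tr W_1$. With
  $\Sigma:=W_0^\tr W_0$ and $K:=\Sigma-X$, it follows that
  \begin{equation}\label{eq:riccati}
    K=Z-Y^\tr\Sigma^{-1}Y=\big(Z-Y^\tr X^{-1}Y\big)+Y^\tr\big(X^{-1}-\Sigma^{-1}\big)Y.
  \end{equation}

  The matrix $K$ is positive semidefinite. Indeed, $P_0v$ and $Q_0v$ are the
  truncations modulo $x^d$ of $(p/\Omega)\,W_0v$ and $(\lambda q/\Omega)\,W_0v$.
  Since $|p/\Omega|^2+|\lambda q/\Omega|^2=1$ on $\T$, this gives
  $\|P_0v\|^2+\|Q_0v\|^2\le\|W_0v\|^2$. Consequently both terms on the right of
  \eqref{eq:riccati} are positive semidefinite.

  Write $[N]:=|\det N|^{1/d}$. Minkowski's determinant inequality states that
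  $[N+N']\ge[N]+[N']$ for positive semidefinite $N,N'$. We have
  $[\Sigma]=\sigma$. Integrality enters in three ways.
  \begin{itemize}
    \item We have $\xi:=[X]\ge p(0)^2+\lambda^2q(0)^2\ge1+\lambda^2$.
    \item Since $\deg q<d$, the matrix $Y=P_0^\tr P_1+Q_0^\tr Q_1$ is upper
      triangular with diagonal $p_0p_d$. Hence $[Y]\ge1$.
    \item Transposing $S$ and reversing the order of the coordinates within each block gives
      the matrix of $(v,v')\mapsto pv+\lambda qv'$. This map is injective, so
      $\det S$ is $\lambda^d$ times a nonzero integer. Hence
      $[Z-Y^\tr X^{-1}Y]\ge\lambda^2/\xi$.
  \end{itemize}
  Put $\kappa:=[K]$ and note that $X^{-1}-\Sigma^{-1}=X^{-1}K\Sigma^{-1}$.
  Applying Minkowski's inequality to $\Sigma=X+K$ and to \eqref{eq:riccati}, we
  find
  \[
    \sigma\ge\xi+\kappa,\qquad
    \kappa\ge\frac{\lambda^2}{\xi}+\frac{\kappa}{\xi\sigma}.
  \]
  Thus $\sigma>1$ and $(\sigma-\xi)(\xi-1/\sigma)\ge\lambda^2$. Expanding the
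  product and using $\xi\ge1+\lambda^2$ yields
  \[
    \sigma+\frac1\sigma\ge\xi+\frac{1+\lambda^2}{\xi}\ge2+\lambda^2.\qedhere
  \]
\end{proof}

\begin{example}[The case $p=1+x$]\label{ex:linear}
  For integers $a$ and $b$,
  \[
    \frac12\int_\T\log\big(|1+x|^2+\lambda^2|a+bx|^2\big)
    =\log\frac{\sqrt{4+\lambda^2(a+b)^2}+\lambda|a-b|}{2}.
  \]
  Taking $(a,b)=(1,0)$ shows that \eqref{eq:res} is sharp. The formula also shows
  that \eqref{eq:res} holds for $p=1+x$ and $q=a+bx$ whenever $a\ne b$. If
  $a+b\ne0$ this is clear, and otherwise $|a-b|\ge2$ and the right-hand side is
  at least $\log(1+\lambda)$.
  \qede
\end{example}

\begin{proposition}[The contribution of poles]\label{prop:pole}
  Suppose that $p,q\in\R_1$ are nonzero with $\deg q<\deg p$, or that $p=1+x$ and
  $q=a+bx$ with integers $a\ne b$. Then
  \[
    \int_\T\ell(|p|,|q|)>0.35.
  \]
\end{proposition}

\begin{proof}
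  The classical log-sine evaluation
  $\frac1\pi\int_0^{\pi/2}\log(r^2\cos^2\phi+s^2\sin^2\phi)\id\phi=\log\frac{r+s}2$,
  for $r,s\ge0$, gives
  \[
    \ell(u,v)=\frac1\pi\int_0^{\pi/2}\log\Big(u^2+\frac{v^2}{16\sin^2\phi}\Big)\id\phi .
  \]
  By Theorem \ref{thm:res} or Example \ref{ex:linear}, therefore,
  \[
    \int_\T\ell(|p|,|q|)\ge\frac2\pi\int_0^{\pi/2}\arsinh\frac1{8\sin\phi}\id\phi
    =\frac2\pi\int_0^{1/8}\int_0^{\pi/2}\frac{\id\phi}{\sqrt{t^2+\sin^2\phi}}\id t.
  \]
  The inner integral is $(1+t^2)^{-1/2}$ times the complete elliptic integral of
  the first kind with complementary modulus $k'=t/\sqrt{1+t^2}\le t$. That elliptic
  integral is at least $\log(4/k')$ by \cite[(19.9.1)]{nist}. So the right-hand
  side is at least
  \[
    \frac2\pi\cdot\frac{8}{\sqrt{65}}\int_0^{1/8}\log\frac4t\id t
    =\frac{2(1+\log32)}{\pi\sqrt{65}}=0.352\ldots.\qedhere
  \]
\end{proof}

\section{Small measures in several variables}\label{sec:several}

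We call $G\in\R_n$ \emph{admissible} if it has dimension at least two and is
coprime to $\bar G$. Every irreducible nonreciprocal polynomial of dimension at
least two is admissible. We call $G$ \emph{small} if
\[
  \mu(G)<\ms+0.015=0.33806\ldots.
\]
Our aim is to show that every small admissible polynomial is a unit trinomial.

\subsection{Face pairs}\label{ssec:faces}

As in \cite{smyth81b}, we look at the faces of the Newton polygon. Let
$G\in\R_2$ be admissible and let $\eta\in\Z^2$ be primitive. After a unimodular
change of variables, which affects neither $\mu$ nor admissibility, we have
$\eta=(0,1)$. Multiply $G$ by a power of $y$ and choose $G^\#\doteq\bar G$ so
that
\[
  G=A(x)+O(y),\qquad G^\#=B(x)+O(y),
\]
with nonzero $A,B\in\R_1$. Up to units, $A$ and $B$ are the parts of $G$ and
$\bar G$ lying on the faces with inner normal $\eta$. We call $(A,B)$ a
\emph{face pair} of $G$.

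For $x\in\T$ let $M(x)$ be the Mahler measure of the polynomial $G(x,\cdot)$.
Since $|G|=|G^\#|$ on $\T^2$, we have
$\log M(x)=T(G(x,\cdot),G^\#(x,\cdot))$. Thus Lemma \ref{lem:schur} applies with
$M=M(x)$ for all but finitely many $x$. In particular
\begin{equation}\label{eq:face}
  \mu(G)=\int_\T\log M(x)\ge T(A,B).
\end{equation}

\begin{example}[A face pair of $1+x+y$]\label{ex:tri}
  For $G=1+x+y$ we take $G^\#=1+(1+x^{-1})y$. The face pair is $(1+x,1)$ and
  \eqref{eq:face} is an equality. Moreover
  $G-(1+x)G^\#=-(1+x+x^{-1})y$, so \eqref{eq:schur} is an equality too.
  \qede
\end{example}

\begin{proposition}[Existence of an unbalanced face pair]\label{prop:unbal}
  A small admissible $G\in\R_2$ has a face pair $(A,B)$ for which $|A|$ and $|B|$
  do not coincide on $\T$.
\end{proposition}

\begin{proof}
  Suppose that $|A|=|B|$ on $\T$ for every face pair.

  Assume first that $A\not\doteq B$ for one of them. Then
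  $\mu(A)=T(A,B)\ge\ell_0$ by Corollary \ref{cor:schur}(b). The polynomial
  $BG-AG^\#$ is nonzero, since otherwise $G$ would divide $A$. Write it as
  $q(x)y^j+O(y^{j+1})$ with $0\ne q\in\R_1$. Put
  $\eps(x):=\log(M(x)/|A(x)|)\ge0$ and $\eps_0:=\int_\T\eps$, so that
  $\mu(G)=\mu(A)+\eps_0$. Inequality \eqref{eq:schur} reads
  $|q|\le4|A|^2\sinh\eps$. As $\mu(q)\ge0$ and $\log\sinh$ is concave,
  \[
    1\le4e^{2\mu(A)}\sinh\eps_0 .
  \]
  But $\mu(A)<0.34$ and $\eps_0<0.34-\ell_0<0.093$, so the right-hand side is
  less than $0.8$. This is a contradiction.

  Hence $A\doteq B$ for every face pair. The Newton polygons of $G$ and $\bar G$
  then have the same edge vectors, so they are translates of each other. Choose
  $G^\#\doteq\bar G$ with the same Newton polygon $\Delta$ as $G$. On each edge
  $G$ and $G^\#$ agree up to sign, and adjacent edges have the same sign because
  they share a vertex. We may therefore assume that $G$ and $G^\#$ agree on the
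  whole boundary of $\Delta$.

  The polynomial $G-G^\#$ is nonzero and its Newton polygon $\Delta'$ lies in the
  interior of $\Delta$. So $\Delta'$ has smaller perimeter than $\Delta$, a
  segment being counted twice. Some edge of $\Delta$ is thus strictly longer than
  the face of $\Delta'$ with the same inner normal. In the corresponding
  variables,
  \[
    G=p(x)+O(y),\qquad G-G^\#=q(x)y^j+O(y^{j+1}),
  \]
  where $j\ge1$, $q\ne0$ and $\deg q<\deg p$. Corollary \ref{cor:schur}(a) gives
  $\log M(x)\ge\ell(|p(x)|,|q(x)|)$. Hence $\mu(G)>0.35$ by Proposition
  \ref{prop:pole}, and $G$ is not small.
\end{proof}

\subsection{Stability of trinomials}\label{ssec:stab}

The second equality in Example \ref{ex:tri} leaves no room for a perturbation
with integer coefficients. The next result makes this precise.

\begin{proposition}[Stability]\label{prop:stab}
  Let $G\in\R_2$ be small and admissible. If $G$ has a face pair with
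  $A\doteq(1\pm x^k)B$ for some $k\ge1$, then $G$ is a unit trinomial.
\end{proposition}

\begin{proof}
  Put $X:=\pm x^k$, and normalize $G^\#$ so that $A=(1+X)B$. For $x\in\T$ let
  \[
    s:=|1+X|,\qquad \eps(x):=\log\frac{M(x)}{|B(x)|\max\{1,s\}}\ge0,
  \]
  and put $\eps_0:=\int_\T\eps$. Then $\mu(G)=\ms+\mu(B)+\eps_0$, so that
  \begin{equation}\label{eq:excess}
    \mu(B)+\eps_0<0.015 .
  \end{equation}
  The function $s$ has the distribution of the length of a two-step uniform
  random walk. Its density on $(0,2)$ is $2/(\pi\sqrt{4-s^2})$, its mean is
  $4/\pi$, and the mean of $s^2$ is $2$. Put $\Phi:=1+X+X^{-1}$. Then
  $\Phi=s^2-1$ on $\T$ and $\mu(\Phi)=0$.

  \emph{The first coefficient.} Since $G^\#$ does not divide $G$, we may write
  \[
    G-(1+X)G^\#=q(x)y^j+O(y^{j+1}),\qquad j\ge1,\quad 0\ne q\in\R_1 .
  \]
  Inequality \eqref{eq:schur} gives
  \[
    |q|\le|B|(1+s)\big(\max\{1,s\}e^{\eps}-\min\{1,s\}e^{-\eps}\big)
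    \le|B\Phi|\,e^{\eps}(1+\rho\eps),
  \]
  where $\rho:=2\min\{1,s\}/|1-s|$ and we used $1-e^{-2\eps}\le2\eps$. Therefore
  \[
    T(q,B\Phi)\le\mu(B)+\eps_0+\int_\T\log(1+\rho\eps).
  \]
  Maximizing over $\eps\ge0$ shows that $\log(1+\rho\eps)\le7\eps+\psi(\rho)$,
  where $\psi(t)=0$ for $t\le7$ and $\psi(t)=\log(t/7)-1+7/t$ for $t\ge7$. If
  $\rho>t\ge7$, then $|1-s|<2/t$, and on this interval the density of $s$ is at
  most $14/(\pi\sqrt{115})<0.416$. So the set where $\rho>t$ has measure at most
  $1.67/t$, and
  \[
    \int_\T\psi(\rho)\le\int_7^\infty\frac{1.67}{t}\Big(\frac1t-\frac7{t^2}\Big)\id t
    =\frac{1.67}{14}<0.12 .
  \]
  With \eqref{eq:excess} we get
  $T(q,B\Phi)<\mu(B)+8\eps_0+0.12<0.24<\ell_0$. By Corollary \ref{cor:schur}(b),
  $q=\upsilon B\Phi$ for a unit $\upsilon\in\R_1$.

  \emph{The remaining coefficients.} Put $w:=-\upsilon y^j$ and
  \[
    N:=1+X+w,\qquad D:=w\bar N=1+(1+X^{-1})w .
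  \]
  Then $N-(1+X)D=\upsilon\Phi y^j$, and hence
  \[
    DG-NG^\#=D\big(G-(1+X)G^\#\big)-\upsilon\Phi y^jG^\#=O(y^{j+1}).
  \]
  If $DG=NG^\#$, then $G$ divides $N$. As a polynomial in $y$, the trinomial $N$
  is irreducible by Eisenstein's criterion, because $1+X$ is squarefree. So
  $G\doteq N$ and we are done.

  Suppose instead that $DG-NG^\#=r(x)y^l+O(y^{l+1})$ with $l>j$ and
  $0\ne r\in\R_1$. Fix $x\in\T$ with $A(x)\ne0$. Let $\Omega$ be the outer
  function of $y$ with $|\Omega|=|G(x,\cdot)|$ on $\T$ and $\Omega(0)=M(x)$. Then
  $g:=G(x,\cdot)/\Omega$ and $h:=G^\#(x,\cdot)/\Omega$ have modulus one on $\T$,
  and
  \[
    Dg-Nh=\frac{r(x)}{M(x)}\,y^l+O(y^{l+1}).
  \]
  The functions $Dg$ and $Nh$ have the same $L^2$ norm and the same Taylor
  coefficients below $y^l$. So their tails, from $y^l$ on, have the same norm.

  If $s\le1$, then $|h(0)|=e^{-\eps}$, so $h_*:=h-h(0)$ has
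  $\|h_*\|^2=1-e^{-2\eps}\le2\eps$. As $l>j$, the tail of $Nh$ is that of $Nh_*$,
  and its norm is at most $(1+s)\|h_*\|$. This bounds the coefficient of $y^l$ in
  $Dg$. By the Cauchy--Schwarz inequality, the coefficient of $y^l$ in $Nh$ has
  modulus at most $\sqrt{1+s^2}\,\|h_*\|$. If $s\ge1$, then $|g(0)|=e^{-\eps}$,
  and the same argument applies with $(N,h)$ and $(D,g)$ interchanged. In both
  cases
  \[
    |r(x)|\le M(x)\big(1+s+\sqrt{1+s^2}\big)\sqrt{2\eps}.
  \]
  We integrate the logarithm of this inequality and use concavity:
  \[
    0\le\mu(r)\le\mu(G)+\log\Big(1+\frac4\pi+\sqrt3\Big)+\frac12\log(2\eps_0)
    <0.339+1.388-1.753<0 .
  \]
  This contradiction completes the proof.
\end{proof}

\subsection{Polynomials linear in one variable}\label{ssec:linear}

It remains to identify the unbalanced face pair. We do so by regarding $A+yB$ as
a polynomial in its own right and expanding it in the other variable.

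\begin{proposition}[Unbalanced pairs]\label{prop:pairs}
  Let $A,B\in\R_1$ be nonzero. Suppose that $|A|$ and $|B|$ do not coincide on
  $\T$ and that $T(A,B)<\ms+0.015$. Then $A\doteq(1\pm x^k)B$ or
  $B\doteq(1\pm x^k)A$ for some $k\ge1$.
\end{proposition}

\begin{proof}
  We may assume that $A$ and $B$ are coprime. Their extreme coefficients are
  $\pm1$, because $T(A,B)<\log2$. So we may take them to be polynomials with
  $A(0)=B(0)=1$.

  We claim that $\deg A\ne\deg B$. Suppose that both equal $d$, and let $A_d,B_d$
  be the leading coefficients. Put $A^*:=x^d\bar A$ and $B^*:=x^d\bar B$. For
  $y\in\T$, the polynomials
  \[
    H_y:=A+yB,\qquad H_y^*:=B^*+yA^*
  \]
  in $x$ have the same modulus on $\T$, and their constant terms are $1+y$ and
  $B_d+yA_d$. Moreover $T(A,B)$ is the mean of $\mu(H_y)$ over $y\in\T$.

  If $A_d=-B_d$, then
  $\mu(H_y)\ge\log\max\{|1+y|,|1-y|\}\ge\frac12\log2>0.34$, which is too large.
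  So $A_d=B_d=:\delta$. We have $A\ne\delta B^*$ because $|A|$ and $|B|$ differ.
  Hence
  \[
    H_y-\delta H_y^*=(a+by)x^j+O(x^{j+1})
  \]
  with $j\ge1$ and integers $a,b$ not both zero. Corollary \ref{cor:schur}(a)
  gives
  \[
    \mu(H_y)\ge\ell(|1+y|,|a+by|)\qquad(y\in\T,\ y\ne-1).
  \]
  If $a\ne b$, then $T(A,B)>0.35$ by Proposition \ref{prop:pole}. If $a=b$, then
  $\mu(H_y)\ge\log|1+y|+\ell_0$ for $y\ne-1$, while
  $\mu(H_{-1})=\mu(A-B)\ge0$. Therefore
  \[
    \log2+4\,T(A,B)\ge\mu(A^4-B^4)=\sum_{y^4=1}\mu(H_y)\ge\log4+3\ell_0,
  \]
  and again $T(A,B)>0.35$. This proves the claim.

  Now $G:=A+yB$ is irreducible and has dimension two. It is nonreciprocal, since
  $|A|$ and $|B|$ differ, and it is small. Its part of lowest degree in $x$ is
  $1+y$, and by the claim its part of highest degree in $x$ is a unit. After
  interchanging $x$ and $y$ we may thus apply Proposition \ref{prop:stab}. It shows
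  that $G$ is a unit trinomial, that is, $\{A,B\}=\{1,\,1\pm x^k\}$.
\end{proof}

\subsection{The extremal property of $1+x+y$}\label{ssec:main}

A sequence $(\ba_k)$ in $\Z^n$ is \emph{generic} if, for each nonzero
$\bb\in\Z^n$, we have $\bb\cdot\ba_k\ne0$ for all large $k$. For
$\ba=(a_1,\ldots,a_n)$ we write $x^{\ba}:=(x^{a_1},\ldots,x^{a_n})$. If $(\ba_k)$
is generic and $F\in\R_n$, then $F(x^{\ba_k})$ has the same nonzero coefficients
as $F$ for all large $k$.

\begin{theorem}[The least nonreciprocal measure in several variables]\label{thm:several}
  Let $G\in\R_n$ be admissible; for instance, let it be irreducible, nonreciprocal and of
  dimension at least two. Then either $G$ is a unit trinomial and
  $M(G)=M(1+x+y)$, or
  \[
    M(G)\ge e^{0.015}\,M(1+x+y)>1.402 .
  \]
\end{theorem}

\begin{proof}
  Suppose that $G$ is small. If $n=2$, Proposition \ref{prop:unbal} provides an
  unbalanced face pair. By \eqref{eq:face} and Proposition \ref{prop:pairs}, after
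  replacing $G$ by $\bar G$ if necessary, this pair satisfies the hypothesis of
  Proposition \ref{prop:stab}. So $G$ is a unit trinomial.

  Let $n\ge3$. After a unimodular change of variables, the highest and the lowest
  power of $x_1$ each occur in a single term of $G$. Take a generic sequence
  $(\ba_k)$ in $\Z^{n-1}$ and put $G_k(x,y):=G(x,y^{\ba_k})$. For large $k$,
  $G_k$ has the same nonzero coefficients as $G$. It also has dimension two,
  because the exponents of the two extreme terms and a third exponent off the
  line through them remain affinely independent.

  Next, $G_k$ is coprime to $\bar G_k$ for large $k$. Indeed,
  $UG+V\bar G=R$ for some $U,V\in\R_n$ and some nonzero $R\in\R_n$ not involving
  $x_1$. For large $k$ we have $R(y^{\ba_k})\ne0$, so a common factor of $G_k$ and
  $\bar G_k$ is, up to a unit, independent of $x$. It then divides the leading
  term of $G_k$ in $x$, and so is an integer up to a unit. This integer divides $G$ and
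  $\bar G$, and hence is $\pm1$.

  Finally, the image of Haar measure under $(x,y)\mapsto(x,y^{\ba_k})$ converges
  weakly to Haar measure on $\T^n$, as one checks on characters. Since $\log|G|$
  is upper semicontinuous, $\limsup\mu(G_k)\le\mu(G)$. Thus $G_k$ is small and
  admissible for large $k$. It is therefore a unit trinomial, and so is $G$.
\end{proof}

\section{Small measures in one variable}\label{sec:one}

To pass from Theorem \ref{thm:several} to one variable we use three published
results.
\begin{enumerate}[(A)]
  \item\label{it:vaaler} (Vaaler \cite{vaaler}.) Let $\mathcal A$ be a real
    matrix with $0<\det(\mathcal A^\tr\mathcal A)\le1$. Then there is a nonzero
    integer vector $v$ such that every entry of $\mathcal Av$ has modulus at
    most $1$.
  \item\label{it:bz} (Bombieri and Zannier; see the appendix to \cite{schinzel}
    and \cite[Thm.~1.6]{bmz}.) For coprime $F_1,F_2\in\R_n$ there is a constant
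    $c$ with the following property. If $\ba\in\Z^n$, and $F_1(x^{\ba})$ and
    $F_2(x^{\ba})$ vanish at a common point of $\C^*$ that is not a root of unity,
    then $\bb\cdot\ba=0$ for some $\bb\in\Z^n$ with $0<\|\bb\|\le c$.
  \item\label{it:lawton} (Boyd \cite{boyd}, Lawton \cite{lawton}.) If
    $F\in\R_n$ is nonzero and $(\ba_k)$ is generic, then
    $\mu(F(x^{\ba_k}))\to\mu(F)$.
\end{enumerate}

\subsection{A relation of bounded length}\label{ssec:length}

The \emph{length} of a polynomial is the sum of the moduli of its coefficients.
Measures of polynomials with bounded length, or with a bounded number of terms, are
well understood; see \cite{ds} and the references there. The following lemma
brings us into that setting. It is in the spirit of Salem's closure theorem
\cite{salem} and Cantor's rationality criterion \cite{cantor}. The splitting of
coefficients into three ranges is the usual device of arithmetic regularity
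lemmas, as in \cite{green}.

\begin{lemma}[A short relation]\label{lem:length}
  There is an absolute constant $L$ with the following property. Let
  $P\in\Z[x]$ satisfy $P(0)\ne0$ and $M(P)\le2$, and put
  $P^*:=x^{\deg P}\bar P$. Then $UP=VP^*$ for some nonzero $U,V\in\R_1$ of length
  at most $L$.
\end{lemma}

\begin{proof}
  Let $\Omega$ be the outer function with $|\Omega|=|P|$ on $\T$ and
  $\Omega(0)=M(P)$. The functions $g:=P/\Omega$ and $h:=P^*/\Omega$ have modulus
  one on $\T$ and real Taylor coefficients. So the numbers
  $c_n:=(g_n^2+h_n^2)^{1/2}$ satisfy $\sum c_n^2=2$. If $UP\ne VP^*$, then the
  lowest nonzero coefficient of $Ug-Vh$ has modulus at least $1/M(P)\ge1/2$. It
  therefore suffices to find $U,V\in\R_1$ of bounded length, not both zero, such
  that every coefficient of $Ug-Vh$ has modulus less than $1/2$.

  For each $r$ there is a number $N(r)$ such that every set $\Lambda\subset\Z$ with
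  $|\Lambda|\le r$ admits a nonempty set $S\subset\Z$ with $|S|\le N(r)$ and
  $|S+\Lambda|\le\frac32|S|$. To see this, let $S_t$ be the set of sums of at most
  $t$ elements of $\Lambda$, repetitions allowed. Then
  $S_t+\Lambda\subset S_{t+1}$ and $|S_t|\le(t+1)^r$, so
  $|S_{t+1}|\le\frac32|S_t|$ for some $t$ bounded in terms of $r$.

  Put $\theta:=1/2000$ and $\tau_0:=1$, and choose once and for all positive
  numbers $\tau_{i+1}<\tau_i$ with $\tau_{i+1}\le1/(2500\,N(2\tau_i^{-2}))$. For
  some $i<2/\theta^2$ we have
  \[
    \sum_{\tau_{i+1}<c_n\le\tau_i}c_n^2\le\theta^2 .
  \]
  Write $g=g^{(1)}+g^{(2)}+g^{(3)}$, collecting the terms with $c_n>\tau_i$, with
  $\tau_{i+1}<c_n\le\tau_i$, and with $c_n\le\tau_{i+1}$. Split $h$ in the same way.
  The set $\Lambda:=\{n:c_n>\tau_i\}$ has at most $2\tau_i^{-2}$ elements. Choose
  $S$ for it as above, and put $m:=|S|$.

  On the Euclidean space of dimension $2m$ formed by the pairs $(U,V)$ of real
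  Laurent polynomials supported on $S$, consider the maps
  $\mathcal L_\nu(U,V):=Ug^{(\nu)}-Vh^{(\nu)}$ and
  $\mathcal L:=\mathcal L_1+\mathcal L_2$. The squared Hilbert--Schmidt norms of
  $\mathcal L$ and $\mathcal L_2$ are at most $2m$ and $m\theta^2$. The rank of
  $\mathcal L_1$ is at most $\frac32m$, so there is an orthonormal basis whose first
  $k:=\lceil m/2\rceil$ vectors lie in the kernel of $\mathcal L_1$. The mean of
  $\|\mathcal Lv\|^2$ is at most $2\theta^2$ over these $k$ vectors. It is at most $2$ over
  the other basis vectors, whose number lies between $m$ and $3k$. Hadamard's
  inequality and the inequality between arithmetic and geometric means give
  \[
    \det\big(300^{-2}I+16\,\mathcal L^\tr\mathcal L\big)
    \le\big(300^{-2}+32\theta^2\big)^k\,33^{3k}<1 .
  \]
  The map $\mathcal L$ has finitely many nonzero rows. By (\ref{it:vaaler}) there
  is a nonzero integer pair $(U,V)$, with coefficients of modulus at most $300$,
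  for which the coefficients of $\mathcal L(U,V)$ have modulus at most $1/4$. Those
  of $\mathcal L_3(U,V)$ have modulus at most $600m\tau_{i+1}<1/4$. Since $m$ is
  absolutely bounded, this pair is as required.
\end{proof}

\begin{proposition}[The limit polynomial]\label{prop:limit}
  Let $P_k\in\Z[x]$ be irreducible and nonreciprocal with $M(P_k)\le2$. After
  passing to a subsequence, there are a polynomial $G\in\R_n$ coprime to $\bar G$
  and a generic sequence $(\ba_k)$ in $\Z^n$ such that
  \[
    G(x^{\ba_k})\doteq P_kC_k,
  \]
  where $C_k$ is a product of cyclotomic polynomials. Moreover $M(P_k)\to M(G)$.
\end{proposition}

\begin{proof}
  Take $U_k,V_k$ from Lemma \ref{lem:length}. Along a subsequence their lists of
  nonzero coefficients are constant. Let $\mathbf e_k\in\Z^t$ list their
  exponents. By a diagonal argument we may assume that, for each $\bb\in\Z^t$,
  either $\bb\cdot\mathbf e_k=0$ for all large $k$ or $\bb\cdot\mathbf e_k\ne0$
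  for all large $k$. The vectors of the first kind form a subgroup with
  torsion-free quotient, say $\Z^n$. For large $k$ the map
  $\bb\mapsto\bb\cdot\mathbf e_k$ factors through this quotient and so defines
  $\ba_k\in\Z^n$. The sequence $(\ba_k)$ is generic, and $U_k=U(x^{\ba_k})$,
  $V_k=V(x^{\ba_k})$ for fixed nonzero $U,V\in\R_n$.

  After cancelling the greatest common divisor of $U$ and $V$, we may assume that
  they are coprime and that
  \begin{equation}\label{eq:UV}
    U(x^{\ba_k})\,P_k=V(x^{\ba_k})\,P_k^*
  \end{equation}
  for all large $k$. Taking moduli on $\T$ shows that $U\bar U-V\bar V$ vanishes
  under each of these substitutions, and hence is zero. By coprimality
  $U\doteq\bar V$. So $G:=V$ is coprime to $\bar G$.

  Since $P_k$ and $P_k^*$ are coprime, \eqref{eq:UV} gives $G(x^{\ba_k})=P_kC_k$,
  where $C_k\in\R_1$ also divides $\bar G(x^{\ba_k})$. For large $k$, all roots of
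  $C_k$ in $\C^*$ are roots of unity by (\ref{it:bz}). Its coefficients have no common
  divisor, because those of $G$ have none. So $C_k$ is a unit times a product of
  cyclotomic polynomials. The last assertion now follows from (\ref{it:lawton}).
\end{proof}

\subsection{The first limit point}\label{ssec:limit}

Call $P\in\Z[x]$ \emph{reduced} if it is not a polynomial in $x^m$ for any
$m\ge2$. If $P(x^m)$ is irreducible and nonreciprocal, then so is $P(x)$, and the
two have the same measure. Hence every element of $\N$ is the measure of a reduced
irreducible nonreciprocal polynomial.

\begin{theorem}[The nonreciprocal spectrum below $1.402$]\label{thm:one}
  Let $\mathcal P$ be the set of reduced irreducible nonreciprocal polynomials
  $P\in\Z[x]$ with $M(P)\le1.402$.
  \begin{enumerate}[(a)]
    \item All but finitely many $P\in\mathcal P$ are, up to sign, the quotient of
      a trinomial $x^a\pm x^b\pm1$ by a product of cyclotomic polynomials.
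    \item For each $\epsilon>0$, only finitely many $P\in\mathcal P$ satisfy
      $|M(P)-\beta|>\epsilon$.
    \item The number $\beta=M(1+x+y)$ is the smallest limit point of $\N$, and the
      only one below $1.402$.  \end{enumerate}
\end{theorem}

\begin{proof}
  Let $(P_k)$ be any sequence of distinct elements of $\mathcal P$. Pass to a
  subsequence as in Proposition \ref{prop:limit}. Then $M(G)\le1.402$, and $G$ is
  not a unit.

  Suppose that $G$ has dimension less than two. Then
  $G(x^{\ba_k})\doteq G_0(x^{n_k})$ with nonzero integers $n_k$ and a fixed
  $G_0\in\R_1$ coprime to $\bar G_0$. Such a $G_0$ does not vanish at any root of
  unity, so $P_k\doteq G_0(x^{n_k})$. As $P_k$ is reduced, $n_k=\pm1$. This is
  impossible because the $P_k$ are distinct.

  Thus $G$ is admissible, and it is a unit trinomial by Theorem
  \ref{thm:several}. So along the subsequence $M(P_k)\to\beta$, and $P_k$
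  eventually has the form described in (a). As the original sequence was arbitrary,
  (a) and (b) follow, and $\N$ has no limit point below $1.402$ other than
  possibly $\beta$.

  That $\beta$ is a limit point is known. For $n\ge3$, the polynomial $x^n+x+1$ has
  a single noncyclotomic irreducible factor \cite{selmer}. This factor is
  nonreciprocal, since a common root of $x^n+x+1$ and $x^n+x^{n-1}+1$ satisfies
  $x^{n-2}=1$. By \cite[Appendix 2]{boyd},
  \begin{equation}\label{eq:boyd}
    \mu(x^n+x+1)=\ms+\frac{c(n)}{n^2}+O\Big(\frac1{n^3}\Big),
  \end{equation}
  where $c(n)=-\sqrt3\,\pi/6$ if $n\equiv2\pmod3$ and $c(n)=\sqrt3\,\pi/18$
  otherwise.
\end{proof}

Theorem \ref{thm:one} and \eqref{eq:boyd} together describe the order structure
at the bottom of $\N$.

\begin{corollary}\label{cor:order}
  The elements of $\N$ below $\beta$ form an increasing sequence that starts at
  $\theta_0$ and converges to $\beta$. Those in $(\beta,1.402]$ form a decreasing
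  sequence with the same limit.
\end{corollary}

\section{Conclusion}

Writing $\N'$ for the set of limit points of $\N$, we now have
\begin{align*}
  \min\N&=M(x^3-x-1)=1.3247179\ldots &&\text{by \cite{smyth71}},\\
  \min\N'&=M(1+x+y)=1.3813564\ldots &&\text{by Theorem \ref{thm:one}},
\end{align*}
and $\beta$ is isolated in $\N'$. It is natural to ask whether the least limit
point of $\N'$ is given by Smyth's other evaluation \cite{smyth81},
$M(1+x+y+z)=\exp(7\zeta(3)/(2\pi^2))=1.5315\ldots$. We have shown only that it
is at least $1.402$, a constant that we have not tried to optimize.

Our argument does not reach reciprocal polynomials, for which the relation in
Lemma \ref{lem:length} is trivial. There the smallest known limit point is Boyd's
$1.255433\ldots$ \cite{boyd}; see \cite{cgl} for recent numerical evidence.
Nor do we determine the finite exceptional set in Theorem \ref{thm:one}(a).

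\begin{example}[The smallest known elements of $\N$]\label{ex:num}
  The five smallest values listed in \cite{survey} all arise from trinomials:
  \begin{align*}
    M(x^5-x^4-1)&=1.324717\ldots, & M(x^7+x^2+1)&=1.349716\ldots,\\
    M(x^8+x+1)&=1.359914\ldots, & M(x^5-x^2+1)&=1.364199\ldots,\\
    M(x^{11}+x^4+1)&=1.367854\ldots.
  \end{align*}
  By Theorem \ref{thm:one}, this pattern can fail only finitely often below
  $1.402$.
  \qede
\end{example}

\end{document}
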